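\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}

\begin{document}

\title{Non-nilpotent localizations of nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A homomorphism $\eta\colon G\to L$ is a localization if every homomorphism
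from $G$ to $L$ extends uniquely along $\eta$ to an endomorphism of $L$.
Farjoun asked whether $L$ must be nilpotent when $G$ is. We show that it need
not be. For each prime $p$ and each $c\ge 3$ we give a finite $p$-group of
class $c$ that has a non-elementary hyperbolic localization, as well as
non-solvable localizations of every infinite cardinality. For $p=2$ these are
the generalized quaternion groups. We also give a finitely generated,
torsion-free example. It follows that homotopy localization does not preserve
nilpotent spaces, even when applied to nilmanifolds.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\label{sect:intro}

\subsection{Overview}
A homomorphism of groups $\eta\colon G\to L$ is called a \emph{localization}
if the map
\begin{equation}
\label{eq:loc}
\Hom(L,L)\longrightarrow \Hom(G,L),\qquad \Psi\longmapsto \Psi\circ\eta,
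\end{equation}
is a bijection. These are the maps that occur as coaugmentations of idempotent
functors on the category of groups \cite{Casacuberta, Libman-nil}.
Abelianization and localization at a set of primes are familiar examples.
A question of Farjoun, which grew out of his theory of homotopy localization
\cite{Farjoun}, asks whether every localization of a nilpotent group is
nilpotent. A companion question asks whether every localization of a finite
$p$-group is surjective. In this paper we answer both in the negative.

Localizations of abelian groups are abelian, and Dwyer and Farjoun proved that
nilpotency of class at most two is preserved; see
\cite{Casacuberta, Libman-nil}. Aschbacher \cite{Aschbacher} studied the
question for finite groups, with positive results in class three (see
Remark~\ref{rem:limits}). Other work restricts the functor instead of the
group. Akhtiamov, Ivanov, and Pavutnitskiy \cite{AIP} showed that right exact
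localizations preserve nilpotency. Recently Ivanov, Kadantsev, and Krasilnikov
\cite{IKK} proved the same for localization with respect to $\Z\to R$, where
$R$ is a binomial ring. Outside the nilpotent world, it is known that finite
groups can have infinite localizations, even arbitrarily large ones, by work of
Libman \cite{Libman-fin}, G\"obel, Rodr\'{\i}guez, and Shelah \cite{GRS}, and
Prze\'zdziecki \cite{Prz-large}.

\subsection{Finite $p$-groups}
Our first result shows that the theorem of Dwyer and Farjoun is sharp at every
prime.

\begin{theorem}
\label{thm:intro-finite}
Let $p$ be a prime and let $c\ge 3$. There is a group $G=G(p,c)$ of order
$p^{c+1}$ and nilpotency class $c$ with the following properties.
\begin{enumerate}
\item There is an injective localization $G\to L$ such that $L$ is a
non-elementary word-hyperbolic group.
\item For every infinite cardinal $\kappa$ there is an injective localization
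$G\to L$ such that $L$ has cardinality $\kappa$ and contains a non-abelian free
group.
\end{enumerate}
\end{theorem}

The smallest of these groups is the generalized quaternion group of order $16$.

\subsection{Torsion-free groups and nilmanifolds}
Torsion in $G$ is not the cause of this behavior.

\begin{theorem}
\label{thm:intro-tf}
There is a finitely generated, torsion-free nilpotent group $G$, of class $5$
and Hirsch length $12$, for which part~\textup{(2)} of
Theorem~\ref{thm:intro-finite} holds.
\end{theorem}

Write $L_f$ for homotopy localization with respect to a map $f$, as in
\cite{Farjoun}.

\begin{corollary}
\label{cor:intro-spaces}
There are a nilpotent space $Y$ and a map $f$ such that $\pi_1(L_fY)$ is not
solvable. One may take $Y$ to be a closed nilmanifold, or the classifying space
of a finite $p$-group for any given prime $p$.
\end{corollary}

\subsection{Towers of extensions and their cocycles}
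Porter and Suciu \cite{PS} describe a
nilpotent group as a tower of Hirsch extensions. Each stage is given by a
cocycle written in binomial polynomials, and these cocycles retain information
that the Lie algebra loses. Some of our examples can be written in this form (Example~\ref{ex:tower}); the
proofs do not depend on the theorems of \cite{PS}.

In Section~\ref{sect:stiff} we add a binomial cocycle to the last stage of a
tower. The effect is that a non-central abelian subgroup $D\subset G$ becomes
indivisible for endomorphisms: each endomorphism of $G$ either kills $D$ or is
injective on it. We then use $D$ as the kernel of a second extension, this time
over a perfect group. The result is a perfect group $S$ with $D$ in its center,
all of whose endomorphisms can be listed (Theorem~\ref{thm:S}). The
localization $L$ is obtained in Section~\ref{sect:loc} by gluing $S$ to $G$
along $D$.

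The group $S/D$ is the rotation subgroup of a two-dimensional Coxeter group,
built in Section~\ref{sect:coxeter} and analyzed in Section~\ref{sect:rigid}.
Replacing the arrows of a graph by copies of a rigid block is a classical
device \cite{PT}. Rigid graphs were used to produce localizations of groups by
Prze\'zdziecki \cite{Prz-graphs}.

\section{Binomial cocycles and stiff nilpotent groups}
\label{sect:stiff}

In this section we isolate the property of $G$ that the construction needs, and
we exhibit groups that have it.

\subsection{Stiff groups}
Let $\gamma_j(G)$ denote the lower central series, with $\gamma_1(G)=G$.

\begin{definition}
\label{def:stiff}
Let $G$ be a finitely generated nilpotent group that is either finite or
torsion-free. We call $G$ \emph{stiff} if, for some $j\ge 2$, the subgroup
$D=\gamma_j(G)$ and its centralizer $K=C_G(D)$ satisfy the following conditions.
\begin{enumerate}
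\item \label{st1} $D$ is abelian and $K\ne G$.
\item \label{st2} Every endomorphism of $G$ is either trivial or injective
on $D$.
\item \label{st3} If $G$ is torsion-free, then $G/K$ is not cyclic and
$\gamma_j(K)=1$.
\end{enumerate}
\end{definition}

\subsection{Finite examples}
Write $\zeta_i(a)=\binom{a}{i}$, and represent the elements of $\F_p$ by
$0,\dots,p-1$. Put
\begin{equation}
\label{eq:tau}
\tau(a,a')=\sum_{i=1}^{p-1}\zeta_i(a)\,\zeta_{p-i}(a')\in\F_p .
\end{equation}
This cocycle generates $H^2$ of the free binomial cup-one algebra over $\F_p$ on
one closed generator \cite[\S8]{PS}. By Vandermonde's identity, $\tau(a,a')$ is
the residue of $\binom{a+a'}{p}$. It therefore equals $1$ if $a+a'\ge p$ and $0$
otherwise, so it is the carrying cocycle of $\Z/p^2$.

Let $\omega$ be a primitive $p$-th root of unity, let $\pi=\omega-1$, and let
$B=\Z[\omega]/(\pi^c)$, an abelian group of order $p^c$. The element
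$\pi^{c-1}\in B$ has order $p$ and is fixed by $\omega$. Hence the formula
\begin{equation}
\label{eq:law}
(b,a)\cdot(b',a')=\bigl(b+\omega^a b'+\tau(a,a')\,\pi^{c-1},\ a+a'\bigr)
\end{equation}
defines a group structure on $B\times\F_p$. We call this group $G(p,c)$. Its
lower central series is given by $\gamma_j=\pi^{j-1}B$ for $j\ge2$, so it has
class $c$. The group $G(2,c)$ is generalized quaternion of order $2^{c+1}$.

\begin{proposition}
\label{prop:finite}
For $c\ge3$ the group $G=G(p,c)$ is stiff.
\end{proposition}

\begin{proof}
Take $D=\gamma_2(G)=\pi B$. The center of $G$ is generated by
$z=(\pi^{c-1},0)$, so $D$ is abelian and not central.

Let $x=(0,1)$, so that $x^p=z$. For $b\in B$ and $0<a<p$ we have
$(bx^a)^p=z^a\ne1$, because $1+\omega^a+\dots+\omega^{a(p-1)}=0$. Thus all
elements of order $p$ lie in $B$.

A non-injective endomorphism $\alpha$ kills $z$, since its kernel meets the
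center. It therefore sends each element of $G\setminus B$ to an element of order
dividing $p$, which lies in $B$. As $G\setminus B$ generates $G$, the image of
$\alpha$ is abelian, and so $\alpha(D)=1$.
\end{proof}

The term $\tau$ is what makes this work. Without it,
$(b,a)\mapsto(\pi b,a)$ would be an endomorphism that is neither trivial nor
injective on $D$.

\subsection{A torsion-free example}
Let $\fm$ be the Lie algebra over $E=\Q(\sqrt{-1})$ with basis $e_1,\dots,e_6$
and nonzero brackets
\[
[e_1,e_i]=e_{i+1}\quad(2\le i\le5),\qquad [e_2,e_3]=e_5,\qquad [e_2,e_4]=e_6 .
\]
For $2\le j\le5$ the ideal $\gamma_j(\fm)$ is spanned by $e_{j+1},\dots,e_6$,
and $\gamma_2(\fm)$ is abelian.

\begin{lemma}
\label{lem:lie}
An $E$-linear endomorphism of $\fm$ is either an automorphism or zero on
$\gamma_4(\fm)$.
\end{lemma}

\begin{proof}
The center of $\fm$ is spanned by $e_6$, and that of $\fm/Ee_6$ by $e_5$. So the
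only ideals not containing $\gamma_4(\fm)$ are $0$ and $Ee_6$. We must show that
$\fm/Ee_6$ does not embed in $\fm$.

In a nilpotent Lie algebra, a subalgebra of codimension one contains the derived
algebra. Hence each $5$-dimensional subalgebra of $\fm$ contains the
$4$-dimensional abelian algebra $\gamma_2(\fm)$. On the other hand, a
$4$-dimensional subalgebra of $\fm/Ee_6$ contains $e_3$ and some
$ae_1+be_2\neq0$. Their bracket is $\pm(ae_4+be_5)\ne0$, so no such subalgebra is
abelian.
\end{proof}

Let $\fg$ be $\fm$ regarded as a Lie algebra of dimension $12$ over $\Q$. By
Malcev's theory \cite{Malcev}, it is the rational Lie algebra of a finitely
generated, torsion-free nilpotent group, and this correspondence is compatible
with homomorphisms, centralizers, and lower central series.

\begin{proposition}
\label{prop:tf}
A finitely generated, torsion-free nilpotent group $G$ with rational Lie algebra
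$\fg$ is stiff.
\end{proposition}

\begin{proof}
Take $D=\gamma_4(G)$, which is abelian. The Lie algebra of $K$ is the $E$-span of
$e_2,\dots,e_6$. Thus $K$ has class two and $G/K$ has Hirsch length two. This
gives conditions \eqref{st1} and \eqref{st3}.

An endomorphism of $G$ induces a $\Q$-linear homomorphism $h\colon\fg\to\fm$.
Extend it $E$-linearly to $\fg\otimes_\Q E\cong\fm\times\fm$. We obtain
$h(\xi)=h_1(\xi)+h_2(\bar\xi)$, where $h_1$ and $h_2$ are $E$-linear
endomorphisms of $\fm$ with commuting images. If both vanish on $\gamma_4(\fm)$,
so does $h$. Otherwise one of them is an automorphism, by Lemma~\ref{lem:lie}.
The other then has central image and vanishes on $\gamma_2(\fm)$, so $h$ is
injective on $\gamma_4(\fm)$. This gives condition \eqref{st2}.
\end{proof}

\section{A labeled graph and its Coxeter group}
\label{sect:coxeter}

Throughout Sections~\ref{sect:coxeter}--\ref{sect:central}, $D$ is a nonzero,
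finitely generated abelian group that is either finite or free. Let $M$ be the
monoid of injective endomorphisms of $D$, and let $A=\Aut(D)\subseteq M$. The
monoid $M$ is countable and contains the central element $-1$. It is
cancellative, since it equals $A$ when $D$ is finite and lies in
$\mathrm{GL}(D\otimes\Q)$ when $D$ is free.

\subsection{A directed graph with endomorphism monoid $M$}
A relation $\mathcal R\subseteq\Lambda\times\Lambda$ is \emph{rigid} if the
identity is the only map $g\colon\Lambda\to\Lambda$ with
$(g\times g)(\mathcal R)\subseteq\mathcal R$. Every set carries a rigid relation
\cite{VPH}. Fix a non-empty set $\Lambda$ and such a relation, taking
$\mathcal R=\emptyset$ if $\Lambda$ is a point. Then $\mathcal R$ contains no
pair $(\lambda,\lambda)$. The set $\Lambda$ serves only to control cardinality;
a single point is enough to answer Farjoun's question.

Let $Q$ be the directed graph with vertex set $M\times\Lambda$ and the following
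colored arrows:
\begin{itemize}
\item $(m,\lambda)\to(mn,\lambda)$, of color $n$, for each $n\in M\setminus\{1\}$;
\item $(m,\lambda)\to(m,\mu)$, of color $\ast$, whenever $\lambda\ne\mu$;
\item $(m,\lambda)\to(m,\mu)$, of color $\ast\ast$, whenever
$(\lambda,\mu)\in\mathcal R$.
\end{itemize}
This graph is connected, has no loops, and uses countably many colors. The monoid
$M$ acts on it by left multiplication.

\begin{lemma}
\label{lem:Q}
Every color-preserving endomorphism $f$ of $Q$ is given by an element of $M$.
\end{lemma}

\begin{proof}
Write $f(1,\lambda)=(m_\lambda,g(\lambda))$. The arrows of color $\ast$ show that
$m_\lambda=m$ does not depend on $\lambda$. Those of color $\ast\ast$ show that
$g$ is the identity. Those of color $n$ then give $f(n,\lambda)=(mn,\lambda)$.
\end{proof}

\subsection{Replacing arrows by icosahedra}
\label{subsec:theta}
Let $\Sigma$ be the $1$-skeleton of the icosahedron. Choose two opposite faces
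and number the vertices of each by $\Z/3$. No edge joins these two faces, since
antipodal vertices are at distance three.

We build a graph $\Theta$ as follows. For each vertex $x$ of $Q$ take a triangle
$T_x$ with vertices $(x,k)$, $k\in\Z/3$. For each arrow $a\colon x\to y$ take a
copy $\Sigma_a$ of $\Sigma$, and identify its two chosen faces with $T_x$ and
$T_y$ according to the numbering. We call the $T_x$ \emph{end triangles}. The
vertices, edges, and faces of $\Sigma_a$ not contained in an end triangle are
called \emph{inner}. Each inner edge has an inner endpoint, and each inner face
has at least two inner edges.

We label each edge $e$ with a prime $\ell_e\ge5$. The edge from $(x,k)$ to
$(x,k+1)$ gets a prime $q_k$ that does not depend on $x$. An inner edge of
$\Sigma_a$ gets a prime that depends only on its position in $\Sigma$ and on the
color of $a$. We take $q_1,q_2,q_3$ and the primes assigned to the various pairs
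(position, color) to be pairwise distinct. Any given finite set of primes can be
avoided.

\begin{lemma}
\label{lem:theta}
The labeled graph $\Theta$ has the following properties.
\begin{enumerate}
\item \label{th1} A complete subgraph has at most three vertices. Every triangle
is an end triangle or an inner face, and its three labels are distinct.
\item \label{th2} Every edge lies in a triangle. Any two triangles are joined by
a chain of triangles in which consecutive terms share an edge.
\item \label{th3} The monoid $M$ acts on $\Theta$ by injective, label-preserving
maps. The group $A$ acts freely on vertices and on unoriented edges.
\end{enumerate}
\end{lemma}

\begin{proof}
No edge joins two different end triangles. So a complete subgraph either lies in
some $T_x$, or contains an inner vertex and lies in the corresponding
$\Sigma_a$. Complete subgraphs of the icosahedron lie in faces, which proves
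\eqref{th1}. Part \eqref{th2} holds because $Q$ is connected. Part \eqref{th3}
holds because $M$ is cancellative.
\end{proof}

\subsection{The Coxeter group}
Let $I$ be the vertex set of $\Theta$, and let
\[
W=\bigl\langle\, s_i\ (i\in I)\ \big|\ s_i^2=1,\ \ (s_is_j)^{\ell_{ij}}=1
\text{ for each edge } \{i,j\}\,\bigr\rangle .
\]
Let $\sgn\colon W\to\{\pm1\}$ send each $s_i$ to $-1$, and let $W^+$ be its
kernel. Since $\Theta$ is connected, $W^+$ is generated by the \emph{rotations}
$r_{ij}=s_is_j$ attached to the edges. The monoid $M$ acts on $W$ by
$m(s_i)=s_{mi}$.

For $J\subseteq I$, the subgroup $W_J=\langle s_i\mid i\in J\rangle$ is the
Coxeter group of the subgraph spanned by $J$, and
$W_J\cap W_{J'}=W_{J\cap J'}$; see \cite[Ch.~4]{Davis}. For an edge $e$, the
group $W_e$ is dihedral of order $2\ell_e$. For a triangle $T$, the group $W_T$
is generated by the reflections in the sides of a hyperbolic triangle, and we
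put $\Delta_T=W_T\cap W^+$.

Let $X$ be the Cayley $2$-complex of $W$. It has a vertex for each $w\in W$, an
edge for each coset $wW_{\{i\}}$, and a $2\ell_e$-gon for each coset $wW_e$. It
is simply connected, and the link of every vertex is $\Theta$. The group
$W\rtimes A$ acts on $X$ by $(w,v)\cdot u=w\,v(u)$, and the stabilizer of the
vertex $u$ is $uAu^{-1}$.

Give each polygon the metric of a regular hyperbolic polygon with side length
$\varepsilon$. The angle $\vartheta$ of the $2\ell$-gon satisfies
$\sin(\vartheta/2)=\cos(\pi/2\ell)/\cosh(\varepsilon/2)$. Since $\ell\ge5$, we
can fix $\varepsilon>0$ so that all angles are at least $2\pi/3$.

\begin{lemma}
\label{lem:X}
With notation as above, the following hold.
\begin{enumerate}
\item \label{x1} The complex $X$ is contractible.
\item \label{x2} A nontrivial element of $W^+\rtimes A$ fixes at most one point
of $X$.
\item \label{x3} Let $H\subseteq W^+\rtimes A$ be a finitely generated subgroup
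with nontrivial center. Then $H\subseteq uAu^{-1}$ for some $u\in W$, or $H$ is
a subgroup of $W^+$ whose order is one of the labels, or $H$ is infinite cyclic.
\item \label{x4} The centralizer in $W^+$ of a nontrivial element of $W^+$ is
abelian.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $J\subseteq I$ be a union of finitely many $A$-orbits, and let
$X_J\subseteq X$ be the Cayley complex of $W_J$. Inner vertices have degree five,
so only finitely many labels occur in the subgraph spanned by $J$. Thus $X_J$ has
finitely many isometry types of cells. Every embedded loop in a vertex link has
at least three edges, and so has length at least $2\pi$. By the link criterion
\cite[II.5]{BH}, $X_J$ is a complete $\mathrm{CAT}(-1)$ space. As $X$ is the
directed union of the $X_J$, part \eqref{x1} follows.

Suppose an element of $W^+\rtimes A$ stabilizes an edge or a polygon. Its image
in $A$ fixes a vertex or an edge of $\Theta$, and so is trivial. Hence the
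element is the identity or a rotation of the polygon. So a nontrivial element
can fix only vertices and centers of polygons. If it fixed two points, it would
fix the geodesic between them in a suitable $X_J$. This proves \eqref{x2}.

For \eqref{x3}, choose $J$ with $H\subseteq W_J\rtimes A$, and let $z\ne1$ be
central in $H$. Cellular isometries of a complex with finitely many isometry
types of cells are semisimple \cite{Bridson}, so $z$ has a fixed point or an axis
in $X_J$. A fixed point is unique, and hence is fixed by $H$. It is a vertex or
the center of a polygon, which gives the first two alternatives. An axis is also
unique, since $X_J$ is $\mathrm{CAT}(-1)$. The group $H$ then acts on it by
translations, and faithfully by \eqref{x2}. An orbit meets each closed cell in a
finite set, and a geodesic segment lies in finitely many cells. So $H$ is a
discrete group of translations, and is infinite cyclic.

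Finally, $W^+\cap uAu^{-1}=1$. By \eqref{x3}, a finitely generated subgroup of
$W^+$ with nontrivial center is therefore cyclic. This proves \eqref{x4}.
\end{proof}

\section{Endomorphisms of the rotation subgroup}
\label{sect:rigid}

In this section we list the endomorphisms of $W^+$. We write $\Ad(w)$ for
conjugation by $w$.

\subsection{Triangle groups}
The group $\Delta_T$ is generated by three rotations whose product is $1$ and
whose orders are distinct primes. Consequently $\Delta_T$ is perfect, and a
homomorphism that kills one of the three rotations kills all of $\Delta_T$. By
Lemma~\ref{lem:theta}\eqref{th2}, the subgroups $\Delta_T$ generate $W^+$, so
$W^+$ is perfect as well.

\begin{lemma}
\label{lem:triangle}
Every nontrivial endomorphism of $\Delta_T$ has the form $\Ad(w)$ with
$w\in W_T$.
\end{lemma}

\begin{proof}
The image is a nontrivial perfect subgroup $P$ of the cocompact Fuchsian group
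$\Delta_T$. Subgroups of infinite index in such a group are free products of
cyclic groups \cite{HKS}, so $P$ has finite index. It is the fundamental group of
a closed, orientable hyperbolic orbifold whose cone orders are among the three
labels of $T$. Since $P$ is perfect, this orbifold has genus zero and no two cone
points of the same order. It therefore has exactly three cone points, and the
same area as the orbifold of $\Delta_T$. Hence $P=\Delta_T$.

Finitely generated linear groups are Hopfian, so the endomorphism is an
automorphism. Every automorphism of a cocompact Fuchsian group is induced by a
homeomorphism of the quotient orbifold \cite{Macbeath}. Here such a homeomorphism
fixes each of the three cone points. It is thus isotopic to the identity or to
the reflection, and the lemma follows.
\end{proof}

\begin{lemma}
\label{lem:triangle-W}
Let $\varphi\colon\Delta_T\to W^+$ be a nontrivial homomorphism. Then there are
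a triangle $T'$, a label-preserving bijection $f\colon T\to T'$, and an element
$w\in W$ such that $\varphi(r_{ij})=w\,r_{f(i)f(j)}\,w^{-1}$ for all distinct
$i,j\in T$.
\end{lemma}

\begin{proof}
Choose a finite set $J$ of minimal size such that the image $P$ is conjugate in
$W$ to a subgroup of $W_J$. Suppose $i,j\in J$ are distinct and not adjacent.
Then $W_J$ is the amalgam of $W_{J\setminus\{i\}}$ and $W_{J\setminus\{j\}}$ over
$W_{J\setminus\{i,j\}}$. The group $P$ is generated by two elements of finite
order whose product has finite order. It therefore fixes a vertex of the
Bass--Serre tree \cite[I.6.5]{Serre}, contradicting minimality.

So $J$ spans a complete subgraph. Since $P$ is nontrivial and perfect, this
subgraph is a triangle $T'$, and $P$ is conjugate into $\Delta_{T'}$. None of the
three rotations of $T$ is killed, so comparing orders of torsion elements shows
that $T'$ has the same labels as $T$. Now apply Lemma~\ref{lem:triangle}.
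\end{proof}

\subsection{From triangles to the whole group}

\begin{theorem}
\label{thm:W}
Every nontrivial endomorphism $\varphi$ of $W^+$ has the form $\Ad(w)\circ m$
with $w\in W$ and $m\in M$.
\end{theorem}

\begin{proof}
If $\varphi$ killed one rotation, it would kill all of them, by
Lemma~\ref{lem:theta}\eqref{th2}. So Lemma~\ref{lem:triangle-W} applies to every
triangle $T$. It provides a triangle $f(T)$, a label-preserving bijection
$f_T\colon T\to f(T)$, and an element $w_T\in W$.

Suppose $T$ and $U$ share the edge $e=\{i,j\}$. The element $\varphi(r_{ij})$
fixes the centers of the polygons $w_TW_{f_T(e)}$ and $w_UW_{f_U(e)}$. By
Lemma~\ref{lem:X}\eqref{x2} these polygons coincide, that is,
\begin{equation}
\label{eq:adjacent}
f_T(e)=f_U(e)\qquad\text{and}\qquad w_T^{-1}w_U\in W_{f_T(e)} .
\end{equation}

We first identify the maps $f_T$. Only the end triangles have labels
$q_1,q_2,q_3$, so $f(T_x)=T_{x'}$ for some vertex $x'$ of $Q$. Now let
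$a\colon x\to y$ be an arrow and let $U$ be an inner face of $\Sigma_a$. The
labels of its inner edges force $f(U)$ to be the face in the same position of
some $\Sigma_{a'}$, where $a'$ has the same color as $a$. The inner faces of
$\Sigma_a$ form an annulus, and so are connected to each other across inner
edges. An inner edge lies in only one icosahedron, so \eqref{eq:adjacent} shows
that $a'$ does not depend on $U$. Applying \eqref{eq:adjacent} to an edge of
$T_x$ and to an edge of $T_y$, we see that $a'$ runs from $x'$ to $y'$. Thus
$x\mapsto x'$ is a color-preserving endomorphism of $Q$. By Lemma~\ref{lem:Q}
there is an $m\in M$ with $f(T)=mT$ for all $T$. Since the labels of a triangle
are distinct, $f_T$ is the restriction of $m$.

It remains to show that the $w_T$ are all equal. If $T$ and $U$ share the edge
$e=\{i,j\}$, then $w_T^{-1}w_U$ lies in the dihedral group $W_{me}$ and commutes
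with the rotation $r_{mi,mj}$. It is therefore a power of that rotation.

Fix a vertex $i$ of some $\Sigma_a$. Let $U_k$, $k\in\Z/5$, be the faces of
$\Sigma_a$ around $i$, numbered so that $U_k$ and $U_{k+1}$ share an edge
$\{i,j_k\}$. The elements $u_k=w_{U_k}^{-1}w_{U_{k+1}}$ satisfy
$u_1u_2u_3u_4u_5=1$. The vertices $mj_k$ are distinct, so
\[
u_k\in W_{\{mi,\,mj_k\}}\cap W_{\{mi\}\cup\{mj_l\,\mid\, l\ne k\}}
=\{1,s_{mi}\}.
\]
Since $u_k\in W^+$, we get $u_k=1$. Hence $w_T$ is constant on the faces of each
$\Sigma_a$, end triangles included. As $Q$ is connected, $w_T$ does not depend on
$T$, and the theorem follows.
\end{proof}

\section{A rigid perfect central extension}
\label{sect:central}

In this section we extend $W^+$ by $D$ along an $M$-equivariant cocycle, and we
lift Theorem~\ref{thm:W} to the extension.

\subsection{The extension}
For the moment, write $D$ additively. Decompose $D$ as a direct sum of cyclic
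groups with generators $d_0,\dots,d_n$, where, if $D$ is finite, the order of
each $d_k$ divides that of $d_0$. For $k>0$ some automorphism sends $d_0$ to
$d_0+d_k$. So the elements $m(d_0)$, $m\in M$, generate $D$. Choose integers
$b_1,b_2,b_3$ with
\begin{equation}
\label{eq:bezout}
b_1q_2q_3+q_1b_2q_3+q_1q_2b_3=1 .
\end{equation}

To each oriented edge $(i,j)$ of $\Theta$ we assign an element
$\beta_{ij}=-\beta_{ji}\in D$. For $x=(m,\lambda)$, the edge from $(x,k)$ to
$(x,k+1)$ gets $b_k\,m(d_0)$. Inner edges get $0$. Then
$\beta_{mi,mj}=m(\beta_{ij})$ for all $m\in M$.

\begin{definition}
\label{def:S}
Let $S$ be the group generated by $D$ and by symbols $y_{ij}$, for all
$i,j\in I$, subject to the relations of $D$ and the following ones:
\[
D\text{ is central},\qquad y_{ij}y_{jk}=y_{ik},\qquad
y_{ij}^{\ell_{ij}}=\beta_{ij}\ \text{ for each oriented edge }(i,j).
\]
\end{definition}

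\begin{lemma}
\label{lem:S}
The assignment $y_{ij}\mapsto s_is_j$ defines a central extension
$1\to D\to S\to W^+\to1$, and the group $S$ is perfect.
\end{lemma}

\begin{proof}
The group $W^+$ acts freely on the $1$-skeleton $X^{(1)}$. The quotient graph has
two vertices, joined by one edge for each $i\in I$. Its fundamental group is
$F=\langle y_{ij}\mid y_{ij}y_{jk}=y_{ik}\rangle$, and $W^+=F/R$ with
$R=\pi_1(X^{(1)})$. Since $X$ is simply connected, $R$ is the normal closure of
the elements $y_{ij}^{\ell_{ij}}$.

Since $X$ is contractible and two-dimensional, the boundary map
$C_2(X)\to H_1(X^{(1)})=R/[R,R]$ is an isomorphism of $W^+$-modules. For each
edge $e$ of $\Theta$, the group $W^+$ permutes the polygons $wW_e$ transitively,
and the stabilizer of a polygon preserves its orientation. Passing to
coinvariants, we find that $R/[F,R]$ is free abelian on the classes
$y_{ij}^{\ell_{ij}}$, one for each unoriented edge. So $\beta$ defines a
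homomorphism $R/[F,R]\to D$. The group $S$ is the pushout of the central
extension $F/[F,R]\to W^+$ along this homomorphism, which proves the first claim.

Let $x=(m,\lambda)$, and let $t_k$ be the image of $y_{(x,k),(x,k+1)}$ in the
abelianization of $S$. There we have $t_1+t_2+t_3=0$ and $q_kt_k=b_k\,m(d_0)$.
Multiplying the first equation by $q_1q_2q_3$ and using \eqref{eq:bezout} gives
$m(d_0)=0$. Hence $D\subseteq[S,S]$. As $W^+$ is perfect, so is $S$.
\end{proof}

\subsection{Endomorphisms of the extension}
Two endomorphisms of $S$ that agree modulo $D$ differ by a homomorphism
$S\to D$. Since $S$ is perfect, we obtain the following principle:
\begin{equation}
\label{eq:principle}
\text{an endomorphism of $S$ is determined by its composite with $S\to W^+$.}
\end{equation}

Because $\beta$ is equivariant, the action of $M$ on $D$ extends to $S$ by
$m(y_{ij})=y_{mi,mj}$. Next, for $k\in I$, define $\sigma_k$ to be inversion on
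$D$, and put
\[
\sigma_k(y_{ij})=y_{ki}\,y_{jk}=y_{ki}\,y_{ji}\,y_{ki}^{-1}.
\]
The first expression shows that $\sigma_k$ respects the relations
$y_{ij}y_{jl}=y_{il}$, and the second that it respects the relations
$y_{ij}^{\ell_{ij}}=\beta_{ij}$. So $\sigma_k$ is an endomorphism of $S$, and it
covers $\Ad(s_k)$. By \eqref{eq:principle}, these maps define an action
$w\mapsto\sigma_w$ of $W$ on $S$. The automorphism $\sigma_w$ covers $\Ad(w)$ and
acts on $D$ by $\sgn(w)$.

\begin{theorem}
\label{thm:S}
Every nontrivial endomorphism $\psi$ of $S$ has the form $\sigma_w\circ m$ with
$w\in W$ and $m\in M$. In particular, it restricts on $D$ to the injective map
$\sgn(w)\,m$.
\end{theorem}

\begin{proof}
Let $\bar\psi\colon S\to W^+$ be the composite of $\psi$ with the projection. By
\eqref{eq:principle} it is nontrivial, so its image is a nontrivial perfect
group. This image centralizes $\bar\psi(D)$, and hence $\bar\psi(D)=1$ by
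Lemma~\ref{lem:X}\eqref{x4}. Thus $\bar\psi$ factors through a nontrivial
endomorphism of $W^+$. That endomorphism is $\Ad(w)\circ m$, by
Theorem~\ref{thm:W}, and \eqref{eq:principle} gives $\psi=\sigma_w\circ m$.
\end{proof}

\section{The localization}
\label{sect:loc}

Let $G$ be a stiff group, with $D=\gamma_j(G)$ and $K=C_G(D)$. We carry out the
preceding construction for this $D$. If $G$ is finite, we choose labels that do
not divide $|G|$.

\subsection{Gluing $S$ to $G$}
Let $\nu\colon G\to A$ be the conjugation action on $D$, and let
$V=\nu(G)\cong G/K$, a nontrivial group. Through $\nu$ the group $G$ acts on
$S$, and $K\supseteq D$ acts trivially. The elements $(d,d^{-1})$ with $d\in D$
form a normal subgroup of $S\rtimes G$. We define
\begin{equation}
\label{eq:L}
L=(S\rtimes G)\big/\{(d,d^{-1})\mid d\in D\}.
\end{equation}
Both $S$ and $G$ embed in $L$, with $L=SG$ and $S\cap G=D$. Let
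$\eta\colon G\to L$ be the inclusion. The subgroup $K$ centralizes $S$ and is
normal in $L$, and
\[
L/S=G/D,\qquad L/K=W^+\rtimes V .
\]
Let $q\colon L\to W^+\rtimes V$ be the projection; then $G=q^{-1}(V)$.

A homomorphism with source $L$ amounts to a pair of homomorphisms, $\psi$ on $S$
and $\varphi$ on $G$, that agree on $D$ and satisfy
\begin{equation}
\label{eq:pair}
\psi\circ\nu(g)=\Ad(\varphi(g))\circ\psi\qquad\text{for all } g\in G .
\end{equation}
We also note that if $\alpha\in\End(G)$ restricts to $m\in M$ on $D$, then
\begin{equation}
\label{eq:intertwine}
m\,\nu(g)=\nu(\alpha(g))\,m\quad\text{in $M$, and hence}\quad
\alpha^{-1}(K)\subseteq K .
\end{equation}

\subsection{Homomorphisms from $G$ to $L$}

\begin{lemma}
\label{lem:move}
For each $u\in W$ there is an automorphism $\theta$ of $L$ with
$\theta(G)=q^{-1}(uVu^{-1})$.
\end{lemma}

\begin{proof}
For $u\in W^+$ an inner automorphism will do. After composing with inner
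automorphisms, it is thus enough to treat $u=s_k$ for one $k\in I$. Put
\[
\psi=\sigma_k\circ(-1),\qquad \varphi(g)=y_{k,\nu(g)k}\cdot g ,
\]
where $-1\in M$. The relations $y_{ij}y_{jl}=y_{il}$ show that $\varphi$ is a
homomorphism. It is the identity on $K$, and $\psi$ is the identity on $D$.

Since $-1$ is central in $M$, both sides of \eqref{eq:pair} cover the
endomorphism $\Ad(s_k)\circ\nu(g)\circ(-1)$ of $W^+$. They are equal by
\eqref{eq:principle}. The resulting endomorphism $\theta$ of $L$ is bijective on
$S$ and induces the identity on $L/S$, so it is an automorphism. Finally,
$q(\theta(g))=s_k\,\nu(g)\,s_k$ and $\theta(K)=K$, which gives the claim.
\end{proof}

\begin{lemma}
\label{lem:dichotomy}
Let $\varphi\colon G\to L$ be a homomorphism with $\varphi(D)\ne1$. Then
$\varphi=\theta\circ\eta\circ\alpha$, where $\theta\in\Aut(L)$ and $\alpha$ is an
endomorphism of $G$ that is injective on $D$.
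\end{lemma}

\begin{proof}
The group $H=q(\varphi(G))$ is finitely generated and nilpotent. Suppose
$H\subseteq uAu^{-1}$ for some $u\in W$. Then $H\subseteq uVu^{-1}$, and
Lemma~\ref{lem:move} gives $\varphi=\theta\circ\eta\circ\alpha$ with
$\alpha\in\End(G)$. By Definition~\ref{def:stiff}\eqref{st2}, $\alpha$ is
injective on $D$.

It remains to exclude the other two cases of Lemma~\ref{lem:X}\eqref{x3}. If $G$
is finite, neither occurs, by our choice of labels. So assume $G$ is
torsion-free, and let $N=q^{-1}(H)$.

Suppose $H$ is a finite cyclic subgroup of $W^+$. Then $N$ is generated by $K$
and an element of $S$, which centralizes $K$. Hence
$\varphi(D)\subseteq\gamma_j(N)=\gamma_j(K)=1$, a contradiction.

Suppose $H$ is infinite cyclic. Then $N=K\rtimes\langle t\rangle$, where $t=sg$
with $s\in S$ and $g\in G$. Since $t$ and $g$ act on $K$ in the same way, there
is a homomorphism $\rho\colon N\to G$ that is the identity on $K$ and sends $t$
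to $g$. We have $\varphi(D)\subseteq[N,N]\subseteq K$, so
$\alpha=\rho\circ\varphi$ agrees with $\varphi$ on $D$. It is therefore injective
on $D$. The image of $\alpha$ lies in $K\langle g\rangle$, so $G/\alpha^{-1}(K)$
is cyclic. By \eqref{eq:intertwine}, $G/K$ is cyclic as well, contrary to
Definition~\ref{def:stiff}\eqref{st3}.
\end{proof}

\subsection{Existence and uniqueness of extensions}

\begin{theorem}
\label{thm:main}
For every stiff group $G$, the inclusion $\eta\colon G\to L$ is a localization.
\end{theorem}

\begin{proof}
Let $\varphi\colon G\to L$ be a homomorphism. Since $S$ is perfect and $L/S$ is
nilpotent, every endomorphism $\Psi$ of $L$ restricts to an endomorphism $\psi$
of $S$. If $\Psi$ extends $\varphi$, then it is determined by $\psi$.

Suppose first that $\varphi(D)=1$. Then $\varphi$ extends through $L\to L/S=G/D$.
For any extension, $\psi$ kills $D$, and so is trivial by Theorem~\ref{thm:S}.
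Hence the extension is unique.

Now suppose that $\varphi(D)\ne1$. Composing $\varphi$ with an automorphism of
$L$ does not change the number of its extensions. By Lemma~\ref{lem:dichotomy} we
may thus assume that $\varphi=\eta\circ\alpha$, where $\alpha\in\End(G)$
restricts to some $m\in M$ on $D$. By \eqref{eq:intertwine}, the pair
$(m,\varphi)$ satisfies \eqref{eq:pair}. So an extension exists.

Let $\Psi$ be any extension. By Theorem~\ref{thm:S} we have
$\psi=\sigma_w\circ m'$, where $m'=\sgn(w)\,m$. Choose $g\in G\setminus K$ and put
$v=\nu(\alpha(g))$. By \eqref{eq:intertwine} we have $v\ne1$ and $m'\nu(g)=vm'$.
Projecting \eqref{eq:pair} to $W^+$ gives
\[
\Ad(w)\circ vm'=v\circ\Ad(w)\circ m'=\Ad(v(w))\circ vm' .
\]
Thus the element $w^{-1}v(w)\in W^+$ centralizes $vm'(W^+)$, which contains a
triangle group. By Lemma~\ref{lem:X}\eqref{x4}, $v(w)=w$. So $v$ fixes both of
the vertices $1$ and $w$ of $X$, and Lemma~\ref{lem:X}\eqref{x2} gives $w=1$.
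Therefore $\psi=m$, and the extension is unique.
\end{proof}

\section{Consequences for groups and spaces}
\label{sect:consequences}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:intro-finite} and~\ref{thm:intro-tf}]
The groups of Propositions~\ref{prop:finite} and~\ref{prop:tf} are stiff, so
Theorem~\ref{thm:main} applies to them, for every choice of $\Lambda$. The
Fuchsian group $\Delta_T\subseteq W^+$ contains a non-abelian free group, and
this lifts to $S\subseteq L$. If $\Lambda$ has infinite cardinality $\kappa$,
then so do $I$, $W$, and $L$.

If $G$ is finite and $\Lambda$ is a point, then $\Theta$ and $K$ are finite. In
this case $L$ acts properly and cocompactly on the $\mathrm{CAT}(-1)$ complex
$X$, and so is word-hyperbolic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:intro-spaces}]
Let $\eta\colon G\to L$ be one of these localizations. Put $Y=BG$ and
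$f=B\eta\colon BG\to BL$. For a discrete group $P$, the space of pointed maps
$BP\to BL$ is weakly equivalent to the discrete set $\Hom(P,L)$. So the bijection
\eqref{eq:loc} says that $BL$ is $f$-local. The map $f$ is an $f$-equivalence,
and hence $L_fY\simeq BL$. For the group of Theorem~\ref{thm:intro-tf}, the space
$BG$ may be taken to be a closed nilmanifold \cite{Malcev}.
\end{proof}

\subsection{The example in terms of Hirsch extensions}
We finish by describing, in the language of \cite{PS}, what $\eta$ does to the
tower of $G$.

\begin{example}
\label{ex:tower}
Let $p\ge5$ and $G=G(p,3)$. Then $B=\F_p[\pi]/(\pi^3)$ and
$\omega^a=1+a\pi+\zeta_2(a)\pi^2$. Write the elements of $G$ as
$(y_0+y_1\pi+y_2\pi^2,\,x)$. The law \eqref{eq:law} is the one attached in
\cite[\S\S7--8]{PS} to the tower of Hirsch extensions with $dx=dy_0=0$ and
\begin{align*}
dy_1&=-x\otimes y_0,\\
dy_2&=-x\otimes y_1-\zeta_2(x)\otimes y_0
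-\sum_{i=1}^{p-1}\zeta_i(x)\otimes\zeta_{p-i}(x).
\end{align*}
Since $S$ is perfect, every nilpotent quotient of $L$ is a quotient of
$G/D=\F_p^2$. So $\eta$ induces an isomorphism on $H^1(-;\F_p)$. The product
$x\cup y_0$ vanishes in $H^2(G;\F_p)$, where $y_1$ kills it. It is nonzero in
$H^2(L;\F_p)$, for otherwise $L$ would map onto the Heisenberg group of order
$p^3$. Thus only the first stage of the tower extends over $L$, although $\eta$
is injective. The later stages lie inside a perfect subgroup.
\end{example}

\begin{remark}
\label{rem:limits}
All of our groups $L$ are infinite, and we do not address the variant of
Farjoun's question in which $L$ is assumed to be finite. Aschbacher's result on
class three \cite{Aschbacher} is sometimes quoted with no hypothesis on $L$. We
have not been able to compare such quotations with the original. The case $c=3$
of Theorem~\ref{thm:intro-finite} shows that some hypothesis is needed. We also
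do not decide whether homotopy localization preserves simply connected spaces.
\end{remark}

\end{document}
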